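\documentclass[oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{quest}[lemma]{Question}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Min}{\mathrm{Min}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\title{Mapping Class Groups Are Not Helly}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setlength\parindent{0pt}
\setlength\parskip{3pt}

\begin{abstract}
Every hierarchically hyperbolic group acts properly and coboundedly on an injective metric space. We show that, for a mapping class group of genus at least three, such a space is never proper and never finite-dimensional. In particular these groups are not virtually Helly, which answers a question of Chalopin--Chepoi--Genevois--Hirai--Osajda. The proof rests on a restriction on the Euler classes of centralisers. The restriction is sharp: a central extension of a hyperbolic group by $\Z^k$ is Helly exactly when its Euler class has rank at most one.
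\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A hierarchically hyperbolic structure \cite{BHS} describes a group only up to bounded error, and one would like to replace it with an exact model. Two such models are available for the mapping class group $\Mod(S)$. The first is combinatorial: Hagen--Mangioni--Sisto \cite{HMS}, confirming a proposal from \cite{BHMS}, build a marking-like graph out of the curve graph and the annular curve graphs. The second is metric: Haettel--Hoda--Petyt \cite{HHP} show that every hierarchically hyperbolic group acts properly and coboundedly on an \emph{injective} space, that is, a geodesic space in which pairwise intersecting closed balls have a common point. Neither construction comes with local finiteness.

A model that is at once combinatorial, injective and locally finite is a locally finite \emph{Helly graph}. Groups acting geometrically on one are called \emph{Helly}. They are biautomatic, and they act cocompactly on finite-dimensional spaces with convex bicombings \cite{CCGHO}. Hyperbolic groups and cocompactly cubulated groups are Helly \cite{Lang,CCGHO}, and so are braid groups \cite{HuangOsajda}. Chalopin--Chepoi--Genevois--Hirai--Osajda \cite{CCGHO} asked whether mapping class groups are Helly, at least virtually. We prove that they are not, and that the theorem of Haettel--Hoda--Petyt cannot be improved in this direction.

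\begin{thmintro}\label{thmintro:main}
Let $S$ be a connected oriented surface of genus $g$, with $p$ punctures and $b$ boundary components. Suppose that $g\geq3$, or that $g=2$ and $p+2b\geq4$. If a finite-index subgroup of $\Mod(S)$ acts metrically properly and coboundedly on an injective space $X$, then $X$ is not proper and has infinite combinatorial dimension. In particular, $\Mod(S)$ is not virtually Helly.
\end{thmintro}

Mapping class groups are quasi-isometric to finite-dimensional CAT(0) cube complexes \cite{Petyt}, hence to Helly graphs. Also, a group that is not Helly can become Helly after multiplying by $\Z$, as the $(3,3,3)$ triangle group does \cite{Hoda,PetytSpriano}. Neither observation yields a Helly group in our case.

\begin{corintro}\label{corintro}
Let $S$ be as in Theorem~\ref{thmintro:main}.
\begin{enumerate}
\item If $g\geq3$ and $b=0$, then no group quasi-isometric to $\Mod(S)$ is Helly.
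\item If $S$ is not the closed surface of genus three, then $\Mod(S)$ is not a direct factor of a Helly group.
\end{enumerate}
\end{corintro}

\subsection*{An obstruction and its converse}
The closest earlier result is the theorem of Kapovich--Leeb \cite{KL} that mapping class groups of genus at least three are not CAT(0). It can be proved by noting that centralisers in CAT(0) groups virtually split, while centralisers of Dehn twists do not \cite{Bridson}. This argument does not transfer to our setting, because centralisers in Helly groups need not virtually split. What survives is a bound on how badly they can fail to split.

Call an injective space \emph{tame} if it is proper or has finite combinatorial dimension. The \emph{Euler rank} of a central extension $\Z^k\to C\to \bar C$ is the dimension of the subspace of $H^2(\bar C;\R)$ spanned by the $k$ components of its Euler class.

\begin{thmintro}\label{thmintro:euler}
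Let $G$ act metrically properly and coboundedly on a tame injective space. Let $Z\cong\Z^k$ be a subgroup of $G$, with centraliser $C$. If $C/Z$ contains a Morse element, then $Z\to C\to C/Z$ has Euler rank at most one.
\end{thmintro}

Over hyperbolic groups there is no other obstruction.

\begin{thmintro}\label{thmintro:converse}
Let $E$ be a central extension of a hyperbolic group by $\Z^k$, where $k\geq1$. The following are equivalent:
\begin{enumerate}
\item $E$ is Helly;
\item some finite-index subgroup of $E$ acts metrically properly and coboundedly on a tame injective space;
\item the Euler rank is at most one.
\end{enumerate}
\end{thmintro}

For instance, the fundamental group of the unit tangent bundle of a closed hyperbolic surface is Helly. On the other hand, let $H$ be the free product of two closed hyperbolic surface groups, and let $E$ be its extension by $\Z^2$ given by the two fundamental classes. Then $E$ is biautomatic \cite{NR} and hierarchically hyperbolic \cite{FFMS}, but not virtually Helly. A hierarchically hyperbolic group that is not Helly was first found by Hughes--Valiunas \cite{HV}. Their obstruction is the failure of biautomaticity, so it is of a different nature.

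Our methods do not settle genus zero, genus one, or genus two with $p+2b\leq3$; see Question~\ref{quest}.

\subsection*{Outline of the paper}
Section~\ref{sec:background} collects the results we quote. In Section~\ref{sec:flats} we show that centralisers inherit actions on injective spaces, and that self-centralising abelian subgroups carry $\ell^\infty$ norms. Section~\ref{sec:dichotomy} contains the main technical result, Theorem~\ref{thm:dichotomy}, and the proof of Theorem~\ref{thmintro:euler}. Theorem~\ref{thmintro:main} and Corollary~\ref{corintro} are proved in Section~\ref{sec:mcg}, and Theorem~\ref{thmintro:converse} in Section~\ref{sec:converse}. In Section~\ref{sec:why} we discuss the hypotheses.

\section{Background on injective spaces}\label{sec:background}

\subsection{Definitions}
All balls are closed. An isometric action is \emph{geometric} if it is metrically proper and cobounded; the space need not be proper.

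\begin{defn}[Injective, Helly]
A non-empty metric space is \emph{injective} if every family of balls $B(x_i,r_i)$ with $d(x_i,x_j)\leq r_i+r_j$ for all $i,j$ has a common point. A connected graph is \emph{Helly} if its vertex set has this property for integer radii. A group is \emph{Helly} if it acts geometrically on a locally finite Helly graph.
\end{defn}

The \emph{combinatorial dimension} of a metric space is the supremum of the dimensions of the injective hulls of its finite subsets. For an injective space it is at most the topological dimension. Injective spaces are complete, so an injective subspace of a tame injective space is tame.

\subsection{Useful facts}
We use the following results.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F:convex} \cite[Proposition 3.8]{Lang} Any two points $y_0,y_1$ of an injective space are joined by a geodesic $(y_t)_{t\in[0,1]}$ with $d(y_t,w)\leq(1-t)d(y_0,w)+t\,d(y_1,w)$ for all $t$ and $w$.
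\item\label{F:fix} \cite[Proposition 1.2]{Lang} If a group acts isometrically on an injective space with bounded orbits, then its fixed set is non-empty and injective.
\item\label{F:nachbin} \cite{Nachbin} An injective normed space of dimension $n$ is linearly isometric to $(\R^n,\ell^\infty)$.
\item\label{F:dress} \cite{Dress}, see also \cite[Section 4]{DL}. Suppose that a metric space has combinatorial dimension less than $n$. Let $P$ be a set of $2n$ points and let $\iota$ be a fixed-point-free involution of $P$. Then some fixed-point-free permutation $\pi\neq\iota$ of $P$ satisfies $\sum_{p} d(p,\pi p)\geq\sum_p d(p,\iota p)$.
\item\label{F:helly} \cite{Lang,CCGHO} A Helly group acts geometrically on a proper injective space.
\end{enumerate}

\subsection{Morse elements}
Let $H$ act geometrically on a geodesic space, fix a point $x_0$, and for $a\in H$ write $x_j=a^jx_0$. The element $a$ is \emph{Morse} if $(x_j)$ is a quasigeodesic, and every quasigeodesic with endpoints on it stays in a neighbourhood of it whose radius depends only on the quasigeodesic constants. This does not depend on the action. Infinite-order elements of hyperbolic groups are Morse, and so are pseudo-Anosov mapping classes \cite{Behrstock}. A Morse element has the following properties.
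\begin{enumerate}[label=(M\arabic*)]
\item\label{M:rec} \cite[Proposition 3.24]{DMS}, \cite{ADT}. There is $\eta>0$ such that for every $K$ there is $M$ as follows. For all large $n$, each path of length at most $Kn$ from $x_0$ to $x_n$ passes within $M$ of some $x_j$ with $\eta n\leq j\leq(1-\eta)n$.
\item\label{M:geod} There is $M'$ such that each geodesic from $x_0$ to $x_n$ passes within $M'$ of every $x_j$ with $0\leq j\leq n$.
\item\label{M:cent} The subgroup $\langle a\rangle$ has finite index in the centraliser of $a$.
\end{enumerate}
To see \ref{M:cent}, let $u$ commute with $a$, and apply \ref{M:rec} to a path through $x_0,ux_0,ux_1,\dots,ux_n,x_n$ with $n$ large. It shows that some $a^iu$ moves $x_0$ by an amount bounded independently of $u$.

\subsection{Euler rank}
Let $Z\cong\Z^k$ be central in $C$. By the five-term exact sequence, the Euler rank of $Z\to C\to C/Z$ is the codimension, in $\Hom(Z,\R)$, of the space of functionals that extend to homomorphisms $C\to\R$. This is the only description we use.

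\begin{rem}[Transfer]\label{rem:transfer}
Let $C'\leq C$ have finite index and let $\chi'\colon C'\to\R$ be a homomorphism. The transfer of $\chi'$, divided by the index, is a homomorphism $C\to\R$. It agrees with $\chi'$ on all elements of $C'$ that are central in $C$.
\end{rem}

\section{Centralisers and flats}\label{sec:flats}

In this section $G$ acts geometrically on an injective space $X$, not necessarily tame, and $x\in X$ is a basepoint. The results here are in the spirit of the flat torus theorem of Descombes--Lang \cite{DLflats}; see also \cite{AHPZ}. We give proofs because we need the minsets to be injective, and we do not assume $X$ to be proper.

\begin{lemma}[Lipschitz selections]\label{lem:selection}
Let $(T,\rho)$ be a countable p.seudometric space. For each $t\in T$ let $B(x_{t,i},r_{t,i})$ be a non-empty family of balls in $X$, and suppose that
\[d(x_{t,i},x_{s,j})\leq r_{t,i}+\rho(t,s)+r_{s,j}\]
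for all indices. Then there is a $1$--Lipschitz map $f\colon T\to X$ with $f(t)\in\bigcap_iB(x_{t,i},r_{t,i})$ for all $t$.
\end{lemma}

\begin{proof}
Enumerate $T$. Choose $f(t)$ in all of the balls $B(x_{s,j},r_{s,j}+\rho(s,t))$, and in the balls $B(f(s),\rho(s,t))$ for $s$ earlier than $t$. Any two of these satisfy the required inequality, by the hypothesis and the earlier choices.
\end{proof}

A \emph{length function} on a group is a non-negative, symmetric, subadditive function that vanishes at the identity.

\begin{lemma}[Displacement sets]\label{lem:displacement}
Let $H\leq G$ be finitely generated, with centraliser $C$. Let $\nu$ be a length function on $H$, and suppose that $d(x,gx)\leq\nu(g)+c$ for some $c$ and all $g\in H$. Then
\[M_\nu=\{y\in X: d(y,gy)\leq\nu(g)\text{ for all }g\in H\}\]
is non-empty and injective. Moreover, it is $C$--invariant and lies in a bounded neighbourhood of $Cx$, so $C$ acts on it geometrically.
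\end{lemma}

\begin{proof}
Give $H$ the pseudometric $\nu(g^{-1}g')$. Let $\mathcal L$ be the set of $1$--Lipschitz maps $H\to X$ at finite distance from the orbit map $g\mapsto gx$, with the supremum metric. Lemma~\ref{lem:selection}, applied to the balls $B(gx,c)$, shows that $\mathcal L$ is non-empty. Applied to the balls $B(f_i(g),r_i)$, where $d(f_i,f_j)\leq r_i+r_j$, it shows that $\mathcal L$ is injective.

The group $H$ acts isometrically on $\mathcal L$ by $(u\cdot f)(g)=uf(u^{-1}g)$. This action preserves the distance to the orbit map, so it has bounded orbits. Its fixed points are the maps $g\mapsto gy$ with $y\in M_\nu$, and they form an isometric copy of $M_\nu$. The first assertion now follows from \ref{F:fix}.

Clearly $C$ preserves $M_\nu$. Let $s_1,\dots,s_m$ generate $H$, and choose $R$ so that the translates of $B(x,R)$ cover $X$. For $y\in M_\nu$ pick $g$ with $gy\in B(x,R)$. Each $gs_ig^{-1}$ moves $x$ by at most $2R+\nu(s_i)$, so only finitely many tuples $(gs_ig^{-1})_i$ arise. Fix elements $g_1,\dots,g_l$ realising them. Then $g^{-1}g_j\in C$ for some $j$, and $d(y,g^{-1}g_jx)\leq R+d(x,g_jx)$.
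\end{proof}

Let $A\leq G$ be free abelian of finite rank. The stable translation length $\|g\|=\lim_m d(x,g^mx)/m$ extends to a seminorm on $A_\R=A\otimes\R$, and $\|g\|\leq d(y,gy)$ for all $y$. We write $A$ additively inside norms and linear functionals. Set
\[\Min(A)=\{y\in X:d(y,gy)=\|g\|\text{ for all }g\in A\}.\]

\begin{prop}[Minsets]\label{prop:min}
The set $\Min(A)$ is non-empty and injective, the centraliser of $A$ acts on it geometrically, and $\|\cdot\|$ is a norm on $A_\R$.
\end{prop}

\begin{proof}
Fix a Euclidean norm $|\cdot|$ on $A_\R$, and put $\nu_\epsilon=\|\cdot\|+\epsilon|\cdot|$. Given $\epsilon'>0$, there are finitely many $u_i\in A$ such that every $g\in A$ can be written as $mu_i+r$ with $m\geq0$ and $|r|\leq\epsilon'|g|+O(1)$. Taking $\epsilon'$ small, we see that for each $\epsilon>0$ there is $c$ with $d(x,gx)\leq\nu_\epsilon(g)+c$ on $A$. Hence $M_{\nu_\epsilon}$ is non-empty.

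For $\epsilon\leq1$ these sets are invariant under the centraliser and contained in $M_{\nu_1}$. By Lemma~\ref{lem:displacement} they all meet a fixed ball $B(x,R)$. Letting $\epsilon\to0$ gives $d(x,gx)\leq\|g\|+2R$, so that lemma applies to $\nu=\|\cdot\|$ itself.

Finally, if $\|\cdot\|$ vanished on a line, then infinitely many $g\in A$ would have $\|g\|\leq1$. This contradicts properness of the action.
\end{proof}

The argument for the next lemma is the one used by Hoda for crystallographic groups \cite{Hoda}.

\begin{lemma}[Flats are cubical]\label{lem:cube}
If $A\cong\Z^n$ has finite index in its centraliser, then there is a basis $\lambda_1,\dots,\lambda_n$ of $A_\R^*$ with $\|u\|=\max_i|\lambda_i(u)|$ for all $u\in A_\R$.
\end{lemma}

\begin{proof}
An orbit of $A$ in $\Min(A)$ is isometric to $(A,\|\cdot\|)$ and coarsely dense. So there is a constant $c$ such that pairwise intersecting balls of $A_\R$ have a common point once their radii are increased by $c$. By rescaling, $c$ can be taken arbitrarily small, and by compactness it can be taken to be zero. Now apply \ref{F:nachbin}.
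\end{proof}

\begin{defn}[Active functionals]\label{defn:active}
In the situation of Lemma~\ref{lem:cube}, for $v\in A-\{0\}$ let
\[\Lambda(v)=\{\lambda\in\{\pm\lambda_1,\dots,\pm\lambda_n\}:\lambda(v)=\|v\|\}.\]
\end{defn}

The set $\Lambda(v)$ is non-empty and linearly independent. It has one element when $v$ points into the interior of a facet of the unit cube, and $n$ elements when $v$ points to a vertex.

\section{A dichotomy for central translations}\label{sec:dichotomy}

\begin{thm}\label{thm:dichotomy}
Let $G$ act geometrically on a tame injective space. Let $Z\leq A\leq G$ be free abelian of ranks $k\leq n$, where $A$ has finite index in its centraliser. Let $C$ be the centraliser of $Z$, and suppose that $C/Z$ contains a Morse element. Let $v\in Z-\{0\}$ be such that all elements of $\Lambda(v)$ have the same restriction $\phi$ to $Z$. Then one of the following holds:
\begin{enumerate}
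\item\label{alt:proper} $|\Lambda(v)|=n-k+1$;
\item\label{alt:bounded} $|\Lambda(v)|=1$, and $\phi$ extends to a homomorphism $C\to\R$.
\end{enumerate}
\end{thm}

The notation of the theorem is in force until Subsection~\ref{subsec:proofs}.

\subsection{The idea}
Consider the product of a tree and a line, and a translation $v$ along the line. With the $\ell^\infty$ metric, a long geodesic in the direction of $v$ can wander through the tree at no cost. With the $\ell^1$ metric, which is also injective, every detour is paid for. We measure the cost of detours by a pseudometric $D$. Injectivity makes the level sets of $D$ convex and mutually parallel. A Morse element then forces $D$ to behave as in one of the two examples: it is either bounded or proper. If $D$ is bounded, then all Busemann functions in the direction of $v$ agree up to bounded error, and tameness lets us average them to a homomorphism.

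\subsection{Heights}
Let $Y=\Min(Z)$, a tame injective space on which $C$ acts geometrically. Since $v$ moves every point of $Y$ by exactly $\|v\|$, the sequence $d(y,v^mw)-m\|v\|$ is non-increasing in $m$ and bounded below by $-d(y,w)$. Define
\[h(y,w)=\lim_{m\to\infty}\bigl(d(y,v^mw)-m\|v\|\bigr),\qquad D(y,w)=h(y,w)+h(w,y).\]
The function $h$ is $C$--invariant, vanishes on the diagonal, satisfies the triangle inequality, and has $|h|\leq d$. So $D$ is a $C$--invariant pseudometric with $D\leq2d$.

For $u\in A$ and large $m$ we have $\|mv+u\|=m\|v\|+\max_{\lambda\in\Lambda(v)}\lambda(u)$. Hence, for $x\in\Min(A)\subseteq Y$,
\begin{equation}\label{eq:onflat}
D(x,ux)=\max_{\lambda\in\Lambda(v)}\lambda(u)-\min_{\lambda\in\Lambda(v)}\lambda(u).
\end{equation}
In the same way $h(w,zw)=\phi(z)$ for all $w\in Y$ and $z\in Z$. The triangle inequality, applied with $z$ and with $z^{-1}$, then gives
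\begin{equation}\label{eq:central}
h(y,zw)=h(y,w)+\phi(z).
\end{equation}
Therefore $D$ descends to $\bar Y=Y/Z$. We give $\bar Y$ the quotient metric $\bar d$. It is a geodesic space on which $C/Z$ acts geometrically, and $D\leq2\bar d$. We use the same letters for points of $Y$ and their images. Put $c=\|v\|+1$.

\begin{lemma}[Level sets are convex and parallel]\label{lem:parallel}
The following hold in $\bar Y$.
\begin{enumerate}
\item\label{item:convex} Any two points $y_0,y_1$ are joined by a geodesic along which $D(\cdot,w)\leq\max_iD(y_i,w)$ for every $w$.
\item\label{item:parallel} For all $y,w$ there is $y'$ with $D(y',w)=0$ and $\bar d(y,y')\leq D(y,w)+c$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{item:convex} Choose lifts at minimal distance, and join them by a geodesic $(y_t)$ as in \ref{F:convex}. It projects to a geodesic of $\bar Y$. Apply the inequality in \ref{F:convex} to the points $v^mw$ and $v^{-m}w$, add, and let $m\to\infty$. This gives $D(y_t,w)\leq(1-t)D(y_0,w)+tD(y_1,w)$.

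\eqref{item:parallel} By \eqref{eq:central} we can choose lifts with $0\leq h(y,w)<\|v\|$, and then $h(w,y)\leq D(y,w)$. So $r=D(y,w)+c$ is strictly larger than both $h(y,w)$ and $h(w,y)$. For large $m$, the balls
\[B(y,r),\qquad B(v^mw,m\|v\|),\qquad B(v^{-m}w,m\|v\|)\]
therefore intersect pairwise. Let $y'$ lie in all three. Since the sequences defining $h$ are non-increasing, $h(y',w)\leq0$ and $h(w,y')\leq0$. Thus $D(y',w)=0$.
\end{proof}

\subsection{Bounded or proper}

\begin{lemma}\label{lem:bounded_or_proper}
Either $D$ is bounded, or $D(x_0,y)\to\infty$ as $\bar d(x_0,y)\to\infty$, where $x_0\in\bar Y$ is any basepoint.
\end{lemma}

\begin{proof}
Suppose the second alternative fails. By Lemma~\ref{lem:parallel}.\eqref{item:parallel} there are points $y$ arbitrarily far from $x_0$ with $D(x_0,y)=0$. By Lemma~\ref{lem:parallel}.\eqref{item:convex} there are such points at every distance from $x_0$. Below, all geodesics are chosen as in that lemma.

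Let $a\in C/Z$ be Morse, and set $x_j=a^jx_0$ and $\kappa=\bar d(x_0,x_1)+c$. Let $\eta$ and $M$ be given by \ref{M:rec} for $K=17\kappa$.

\textbf{Step 1: $D$ is bounded along the axis of $a$.} Let $N$ be large. Choose $y$ with $D(x_0,y)=0$ and $\bar d(x_0,y)=5\kappa N$. As $D(y,x_N)\leq2\kappa N$, there is $y'$ with $D(y',x_N)=0$ and $\bar d(y,y')\leq3\kappa N$. The path
\[[x_0,y]\cup[y,y']\cup[y',x_N]\]
has length at most $17\kappa N$, so it passes within $M$ of some $x_j$ with $\eta N\leq j\leq(1-\eta)N$.

The middle segment stays at distance at least $2\kappa N$ from $x_0$, hence at least $\kappa N>M$ from $x_j$. So it is the first or the last segment that comes close to $x_j$. The function $D(\cdot,x_0)$ vanishes on the first, and $D(\cdot,x_N)$ vanishes on the last. Hence $D(x_0,x_m)\leq2M$ for $m=j$ or for $m=N-j$.

We have found arbitrarily large $m$ with $D(x_0,x_m)\leq2M$. For such $m$, we have $D(x_0,\cdot)\leq2M$ along $[x_0,x_m]$. By \ref{M:geod},
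\begin{equation}\label{eq:axis}
D(x_0,x_j)\leq2M+2M'\quad\text{for all }j\geq0.
\end{equation}

\textbf{Step 2: $D$ is bounded.} Fix $w\in\bar Y$, and let $N$ be large. By \eqref{eq:axis} and Lemma~\ref{lem:parallel}.\eqref{item:parallel}, there are $y,y'$ with $D(y,w)=D(y',w)=0$ such that $\bar d(x_0,y)$ and $\bar d(x_N,y')$ are bounded independently of $N$. Apply \ref{M:rec} to $[x_0,y]\cup[y,y']\cup[y',x_N]$. This time the outer segments are too short to come within $M$ of the point $x_j$ so obtained, so the middle one does. Since $D(\cdot,w)$ vanishes on it, $D(w,x_j)\leq2M$. By \eqref{eq:axis}, $D(w,x_0)\leq4M+2M'$.
\end{proof}

\subsection{Averaging Busemann functions}
The next lemma is the only place where tameness is used.

\begin{lemma}\label{lem:average}
If $D$ is bounded, then $\phi$ extends to a homomorphism $C\to\R$.
\end{lemma}

\begin{proof}
Fix $x\in Y$, and for $w\in Y$ let $b_w=h(w,\cdot)$. By the triangle inequality,
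\[-h(w',w)\leq b_w-b_{w'}\leq h(w,w'),\]
so $b_w-b_{w'}$ is a bounded function of oscillation at most $D(w,w')$. Let $\mathcal A$ be the space $b_x+\ell^\infty(Y)$ modulo constant functions. It is an affine space over the Banach space $\ell^\infty(Y)/\R$. The group $C$ acts on $\mathcal A$ by affine isometries, and $g\cdot b_w=b_{gw}$. We claim that the invariant set $\mathcal B=\{[b_w]:w\in Y\}$ is weakly relatively compact.

\textbf{If $Y$ is proper}: By Lemma~\ref{lem:parallel}.\eqref{item:parallel}, every point of $Y$ is at $D$--distance zero from a point of a fixed ball. So $\mathcal B$ is the image of a compact set under the Lipschitz map $w\mapsto[b_w]$.

\textbf{If $Y$ has combinatorial dimension less than $l$}: Consider the bounded function
\[k(w,y)=h(w,y)-h(w,x)-h(x,y).\]
It is enough to show that the functions $k(w,\cdot)$ form a weakly relatively compact subset of $\ell^\infty(Y)$. If they do not, then Grothendieck's criterion \cite{Grothendieck} gives sequences $(w_i),(y_j)$ for which the two iterated limits of $k(w_i,y_j)$ exist and are different, say $\alpha>\beta$. Passing to finite subsequences, and reversing their order if necessary, we find $w_1,\dots,w_l$ and $y_1,\dots,y_l$ such that $k(w_i,y_j)$ is as close as we like to $\alpha$ for $i\leq j$, and to $\beta$ for $i>j$.

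Every non-trivial permutation $\pi$ has $\pi(i)<i$ for some $i$. So the identity is the unique permutation maximising $\sum_ik(w_i,y_{\pi(i)})$, or equivalently $\sum_ih(w_i,y_{\pi(i)})$. Now put $p_i=v^{-m}w_i$ and $q_j=v^my_j$. As $m\to\infty$,
\[d(p_i,q_j)=2m\|v\|+h(w_i,y_j)+o(1),\]
while the distances among the $p_i$, and among the $q_j$, do not change. For large $m$, the involution $p_i\leftrightarrow q_i$ is therefore the unique permutation of these $2l$ points with maximal total displacement. This contradicts \ref{F:dress}, and proves the claim.

By Krein's theorem, the closed convex hull of $\mathcal B$ is weakly compact. By the Ryll-Nardzewski theorem \cite{RN}, the group $C$ fixes some class $[b]\in\mathcal A$. Thus $\chi(g)=b(gy)-b(y)$ does not depend on $y$, and $\chi$ is a homomorphism. Since $b-b_x$ is bounded, \eqref{eq:central} gives $m\chi(z)=m\phi(z)+O(1)$ for $z\in Z$. So $\chi$ extends $\phi$.
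\end{proof}

\subsection{Proofs of the dichotomy and of Theorem~\ref{thmintro:euler}}\label{subsec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
The right-hand side of \eqref{eq:onflat} is a seminorm on $A_\R$. Its kernel $V$ contains $Z_\R$. Since $\Lambda(v)$ is linearly independent, $\dim V=n-|\Lambda(v)|+1$.

If $D$ is bounded, then $V=A_\R$, so $|\Lambda(v)|=1$. Together with Lemma~\ref{lem:average}, this gives \eqref{alt:bounded}.

Otherwise, the second alternative of Lemma~\ref{lem:bounded_or_proper} holds. If $V\neq Z_\R$, then there are elements $u\in A$ at bounded distance from $V$ and arbitrarily far from $Z_\R$. For these, $D(x,ux)$ is bounded while $\bar d(x,ux)=\min_{z\in Z}\|u+z\|$ is not, a contradiction. So $\dim V=k$, which is \eqref{alt:proper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmintro:euler}]
Let $a\in C$ map to a Morse element of $C/Z$, and let $A=\langle a,Z\rangle\cong\Z^{k+1}$. By \ref{M:cent}, $A$ has finite index in its centraliser. By Lemma~\ref{lem:cube}, the unit ball of $Z_\R$ is a polytope, and the functionals defining its facets span $Z_\R^*$.

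Let $\phi$ be one of these functionals, and choose $v\in Z$ in the open cone over its facet. Then all elements of $\Lambda(v)$ restrict to $\phi$. If $\phi$ does not extend to $C$, then Theorem~\ref{thm:dichotomy} gives $\Lambda(v)=\{\lambda,\lambda'\}$ with $\lambda\neq\pm\lambda'$. The difference $\lambda-\lambda'$ spans the annihilator of $Z$ in $A_\R^*$, which is a line. Since the $\lambda_i$ form a basis, this line determines the pair $\{\lambda,\lambda'\}$ up to sign, and so it determines $\phi$ up to sign.

Thus all facet functionals extend to $C$, except possibly for one pair $\pm\phi$. Those that extend span a subspace of codimension at most one.
\end{proof}

\section{Mapping class groups are not Helly}\label{sec:mcg}

Mapping classes preserve the orientation and fix the boundary pointwise. Throughout this section, $\Gamma$ is a finite-index subgroup of $\Mod(S)$.

\subsection{Centralisers of multitwists}
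Let $\sigma$ be a multicurve containing the boundary components of $S$. Let $Z_\sigma$ be the intersection of $\Gamma$ with the group generated by the Dehn twists about the curves of $\sigma$; it is free abelian of rank $|\sigma|$. Its centraliser $C_\sigma$ in $\Gamma$ consists of the elements of $\Gamma$ fixing each curve of $\sigma$. Cutting along $\sigma$ shows that $C_\sigma/Z_\sigma$ is commensurable with the product of the mapping class groups of the components of $S-\sigma$, viewed as punctured surfaces \cite[Chapter 3]{FM}. We use two special cases.
\begin{itemize}
\item If $\sigma$ is a pants decomposition, then $Z_\sigma$ has finite index in $C_\sigma$.
\item If exactly one component of $S-\sigma$ is not a thrice-punctured sphere, then $C_\sigma/Z_\sigma$ contains a Morse element, given by a pseudo-Anosov on that component.
\end{itemize}

The following use of the transfer goes back to Bridson \cite{Bridson} and Putman \cite{Putman}.

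\begin{lemma}\label{lem:vanish}
Suppose that some component of $S-\sigma$ is the interior of a compact surface $F$ of genus two with two boundary components. Then every homomorphism $C_\sigma\to\R$ vanishes on those powers of the twists about the curves of $\partial F$ that lie in $\Gamma$.
\end{lemma}

\begin{proof}
The preimage of $\Gamma$ under $\Mod(F)\to\Mod(S)$ has finite index in $\Mod(F)$, and it maps into $C_\sigma$. Boundary twists are central in $\Mod(F)$. So a counterexample would give a non-zero homomorphism $\Mod(F)\to\R$, by Remark~\ref{rem:transfer}. However, $\Mod(F)$ has finite abelianisation \cite{Korkmaz}.
\end{proof}

\subsection{The general case}

\begin{prop}\label{prop:general}
Let $S$ be as in Theorem~\ref{thmintro:main}, but not closed of genus three, and let $m\geq0$. Then $\Gamma\times\Z^m$ has no geometric action on a tame injective space.
\end{prop}

\begin{proof}
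There is a compact subsurface $F\subseteq S$ of genus two, with two boundary curves whose twists generate a copy of $\Z^2$ in $\Mod(S)$. Indeed, if $g\geq3$ we take $F$ with connected complement, and by assumption this complement is not an annulus. If $g=2$, the inequality $p+2b\geq4$ lets us take $F$ so that each of the two complementary pieces contains a boundary component or at least two punctures.

Extend $\partial F\cup\partial S$ to a multicurve $\sigma$ that cuts the complement of $F$ into pairs of pants. The centraliser of $Z=Z_\sigma\times\Z^m$ is $C=C_\sigma\times\Z^m$, and $C/Z$ contains a Morse element. By Lemma~\ref{lem:vanish}, all homomorphisms $C\to\R$ vanish on a common rank-two subgroup of $Z$. So the Euler rank is at least two, and Theorem~\ref{thmintro:euler} applies.
\end{proof}

\subsection{The closed surface of genus three}
In this case there is no subsurface as above, and we use Theorem~\ref{thm:dichotomy} directly.

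\begin{prop}\label{prop:three}
If $S$ is closed of genus three, then $\Gamma$ has no geometric action on a tame injective space.
\end{prop}

\begin{proof}
Suppose that it has one. Let $\gamma_1,\gamma_2,\gamma_3$ be disjoint curves whose union does not separate $S$, and extend them to a pants decomposition $\sigma$. Put $A=Z_\sigma\cong\Z^6$, with coordinates $\lambda_1,\dots,\lambda_6$ as in Lemma~\ref{lem:cube}. Let $t_i$ generate $Z_{\gamma_i}$.

\textbf{One curve.} Apply Theorem~\ref{thm:dichotomy} to $Z=Z_{\gamma_i}$ and $v=t_i$. The complement of $\gamma_i$ is connected of genus two, so Lemma~\ref{lem:vanish} excludes the second alternative. Hence $|\Lambda(t_i)|=6$. In other words,
\[e_i=\frac{1}{\|t_i\|}\bigl(\lambda_1(t_i),\dots,\lambda_6(t_i)\bigr)\in\{\pm1\}^6.\]
The vectors $e_1,e_2,e_3$ are linearly independent.

\textbf{Two curves.} Let $i\neq j$, and take $Z=Z_{\gamma_i\cup\gamma_j}$ and $v=t_i+t_j$. Since $e_i\neq-e_j$, the two vectors agree in some coordinate. So $\|v\|=\|t_i\|+\|t_j\|$, and $\Lambda(v)$ has one element for each coordinate in which they agree. Each of these functionals sends $t_i$ to $\|t_i\|$ and $t_j$ to $\|t_j\|$, so they have the same restriction to $Z$. As $S-(\gamma_i\cup\gamma_j)$ is connected, Theorem~\ref{thm:dichotomy} applies. It says that $e_i$ and $e_j$ agree in exactly one or exactly five coordinates.

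\textbf{Three curves.} This last condition is unaffected by changing the sign of $e_2$ or $e_3$. We may therefore assume that each of them differs from $e_1$ in exactly one coordinate. These coordinates are distinct, because $e_2\neq e_3$. Then $e_2$ and $e_3$ agree in exactly four coordinates, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmintro:main}]
Combine Propositions~\ref{prop:general} and~\ref{prop:three} with \ref{F:helly}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corintro}]
Let $G$ be Helly. By \ref{F:helly}, it acts geometrically on a proper injective space $X$.

Suppose that $G$ is quasi-isometric to $\Mod(S)$, with $g\geq3$ and $b=0$. By quasi-isometric rigidity \cite{BKMM}, a finite-index subgroup of $G$ maps onto a finite-index subgroup $\Gamma\leq\Mod(S)$ with finite kernel. By \ref{F:fix}, the fixed set of this kernel is non-empty and injective, and $\Gamma$ acts on it geometrically. This contradicts Theorem~\ref{thmintro:main}.

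Suppose instead that $G=\Mod(S)\times H$. Apply Lemma~\ref{lem:displacement} to $H$, with $\nu(g)=d(x,gx)$. It shows that the product of $\Mod(S)$ with the centre of $H$ acts geometrically on a proper injective space. In particular this centre is finitely generated, so it contains some $\Z^m$ with finite index. This contradicts Proposition~\ref{prop:general}.
\end{proof}

\section{A converse for central extensions of hyperbolic groups}\label{sec:converse}

\begin{thm}\label{thm:Z_extension}
Every central extension $\langle z\rangle\to E\to H$ of a hyperbolic group $H$ by $\Z$ is Helly.
\end{thm}

Theorem~\ref{thm:dichotomy} suggests that $z$ should point to a vertex of the unit cube, as the Garside element does in the Helly graphs of \cite{HuangOsajda}. So we first build a height function $h$ for which every detour has a cost, and then complete it. The completion is an integer version of the directed tight span \cite{HK}. The proof of local finiteness follows Lang's argument with cone types \cite{Lang}.

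\subsection{The height function}
The Euler class of $E$ is bounded \cite{NR}, so there is a homogeneous quasimorphism $q\colon E\to\R$ with $q(xz)=q(x)+1$ for all $x$. Let $T\subseteq E$ be a finite symmetric set mapping onto a generating set of $H$. For points of $E$, we write $|x,y|$ and $(x\cdot y)_w$ for the word distance and the Gromov product of their images in $H$. Let $\delta$ be a hyperbolicity constant for these Gromov products.

Choose an integer $K$ such that $K-1$ is at least $\max_T|q|$ plus the defect of $q$, and define
\[h(x,y)=\min\{Km+j:\ x^{-1}y=t_1\cdots t_mz^j\text{ with }t_i\in T\}.\]
For any such expression we have $|q(x^{-1}y)-j|\leq(K-1)m$. So the minimum exists, and
\begin{equation}\label{eq:h_bounds}
q(x^{-1}y)+|x,y|\leq h(x,y)\leq q(x^{-1}y)+2K|x,y|.
\end{equation}
Moreover, an optimal expression has $m\leq2K|x,y|$. The function $h$ is left-invariant, satisfies the triangle inequality, and has $h(x,x)=0$ and $h(x,yz)=h(x,y)+1$. As before put $D(x,y)=h(x,y)+h(y,x)$, so that
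\[2|x,y|\leq D(x,y)\leq4K|x,y|.\]

Subwords of optimal expressions are optimal. Hence optimal expressions trace out uniform quasigeodesics in $H$, which we call \emph{optimal paths}. By the Morse lemma there is $c_0$ such that, for all $x,y,w$, each optimal path from $x$ to $y$ passes within $(x\cdot y)_w+c_0$ of $w$. If $u$ lies over a vertex of an optimal path from $x$ to $y$, then $h(x,y)=h(x,u)+h(u,y)$. Define the \emph{detour}
\[\Delta(x,w,y)=h(x,w)+h(w,y)-h(x,y)\geq0.\]

\begin{lemma}\label{lem:detour}
There is $c_1$ such that $(x\cdot y)_w-c_1\leq\Delta(x,w,y)\leq4K\bigl((x\cdot y)_w+c_0\bigr)$ for all $x,y,w$.
\end{lemma}

\begin{proof}
If $u$ lies over an optimal path from $x$ to $y$, then $\Delta(x,w,y)\leq D(u,w)$. This gives the upper bound. For the lower bound, let $u$ lie over a coarse centre of the triangle in $H$ spanned by $x,y,w$. We have the identity
\[\Delta(x,w,y)=D(u,w)+\Delta(x,u,y)-\Delta(x,u,w)-\Delta(w,u,y).\]
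The last two terms are uniformly bounded, by the upper bound. Also $D(u,w)\geq2|u,w|$, and $|u,w|$ agrees with $(x\cdot y)_w$ up to a uniform error.
\end{proof}

\subsection{The graph of cuts}
A \emph{cut} is a pair of functions $f,g\colon E\to\Z$ such that
\[f(x)=\max_y\bigl(h(x,y)-g(y)\bigr),\qquad g(y)=\max_x\bigl(h(x,y)-f(x)\bigr).\]
We abbreviate these equations as $f=g^*$ and $g=f^*$. The operation $*$ reverses inequalities, and adding a constant to its argument subtracts that constant from its value. Each $w\in E$ gives a cut $\hat w=(h(\cdot,w),h(w,\cdot))$. For every cut and all $x,w$,
\begin{equation}\label{eq:cut}
-g(w)\leq f(x)-h(x,w)\leq f(w).
\end{equation}
Also $f(xz)=f(x)-1$ and $g(yz)=g(y)+1$.

Let $\mathcal V$ be the set of cuts, with the metric $\sup|f-f'|=\sup|g-g'|$. By \eqref{eq:cut}, the distance from $(f,g)$ to $\hat w$ is $\max\{f(w),g(w)\}$, so all distances are finite. The group $E$ acts isometrically on $\mathcal V$. The action is metrically proper, because by \eqref{eq:h_bounds} the distance from $\hat x$ to $\hat y$ is at least $|q(x^{-1}y)|+|x,y|$.

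\begin{lemma}[Helly property]\label{lem:cuts_helly}
The space $\mathcal V$ is the vertex set of a Helly graph, with its path metric.
\end{lemma}

\begin{proof}
Let $(f_i,g_i)$ be cuts, and let $r_i\geq0$ be integers such that the $i$--th and $j$--th cuts are at distance at most $r_i+r_j$. Put $f_0=\min_i(f_i+r_i)$ and $g_0=\min_i(g_i+r_i)$. Since
\[f_i(x)+r_i+g_j(y)+r_j\geq f_j(x)+g_j(y)\geq h(x,y),\]
these functions are finite and $g_0^*\leq f_0$. Set $f=g_0^*$ and $g=f^*$. Then $g\leq g_0$ and $g^*=f$, so $(f,g)$ is a cut. We have $f\leq f_i+r_i$, and $g\leq g_i+r_i$ implies $f\geq f_i-r_i$. So $(f,g)$ lies in all the given balls.

The case of two balls shows that the metric is the path metric of the graph in which cuts at distance one are adjacent.
\end{proof}

\begin{lemma}[Coboundedness]\label{lem:cobounded}
Every cut is uniformly close to some $\hat w$.
\end{lemma}

\begin{proof}
Let $(f,g)$ be a cut, and choose $w$ minimising the non-negative function $\Phi=f+g$. Multiplying $w$ by a power of $z$, we can assume that $f(w)=0$. It then suffices to bound $\Phi(w)$.

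Let $\ell$ be a positive integer, to be fixed below, and put $R=4K\ell$. Consider the non-empty sets
\[P=\{x:h(x,w)-f(x)>g(w)-R\},\qquad Q=\{y:h(w,y)-g(y)>f(w)-R\}.\]
For $x\in P$ and $y\in Q$ we have $\Delta(x,w,y)>\Phi(w)-2R$. Suppose that $\Phi(w)$ is very large compared with $\ell$. By Lemma~\ref{lem:detour}, all the products $(x\cdot y)_w$ with $x\in P$ and $y\in Q$ exceed $\ell+\delta$. By hyperbolicity, any two points of $P\cup Q$ then have Gromov product at least $\ell$ at $w$.

Let $w'$ lie over the point at distance $\ell$ from $w$ on a geodesic towards a point of $P$. Every geodesic from $w$ to $P\cup Q$ passes uniformly close to $w'$. So Lemma~\ref{lem:detour} gives a constant $c_2$, independent of $\ell$ and of the cut, with
\[\Delta(w,w',y)\leq c_2\quad\text{for }y\in Q,\qquad\Delta(x,w',w)\leq c_2\quad\text{for }x\in P.\]
For $y\in Q$ it follows that $h(w',y)-g(y)\leq f(w)-h(w,w')+c_2$. For $y\notin Q$, since $D(w,w')\leq R$, we have
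\[h(w',y)-g(y)\leq h(w',w)+f(w)-R\leq f(w)-h(w,w').\]
Hence $f(w')\leq f(w)-h(w,w')+c_2$. Symmetrically, $g(w')\leq g(w)-h(w',w)+c_2$. Adding these gives $\Phi(w')\leq\Phi(w)-2\ell+2c_2$. If we fix $\ell>c_2$, this contradicts the choice of $w$.
\end{proof}

\begin{lemma}[Local finiteness]\label{lem:locally_finite}
For each integer $r$, only finitely many cuts lie within distance $r$ of $\hat1$.
\end{lemma}

\begin{proof}
Choose an integer $r_1>2r+c_1+\delta$, and let $B\subseteq E$ be the preimage of the ball of radius $r_1+c_0$ about the identity of $H$. Fix a geodesic from the identity to each element of $H$. The \emph{type} of $x\in E$ consists of two pieces of data:
\begin{itemize}
\item the initial segment of length $\min\{r_1,|1,x|\}$ of the geodesic to the image of $x$;
\item the restriction to $B$ of the function $h(x,\cdot)-h(x,1)$.
\end{itemize}
There are finitely many types. Indeed, the function is determined by its values on one point of each fibre, and its value at $u$ is an integer between $-h(u,1)$ and $h(1,u)$.

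Let $(f,g)$ be a cut within $r$ of $\hat1$. The function $f-h(\cdot,1)$ takes values in $[-r,r]$, so it suffices to show that it depends only on the type. Let $x,x'$ have the same type, and choose $y$ with $f(x')=h(x',y)-g(y)$. Since $h(x',1)\leq f(x')+g(1)$ and $h(1,y)\leq f(1)+g(y)$, we get $\Delta(x',1,y)\leq2r$. By Lemma~\ref{lem:detour}, $(x'\cdot y)_1\leq2r+c_1$.

Either $x$ and $x'$ have the same image in $H$, or $(x\cdot x')_1\geq r_1$. In both cases $(x\cdot y)_1\leq r_1$, by hyperbolicity. So an optimal path from $x$ to $y$ passes under some $u\in B$, and
\begin{align*}
f(x)-h(x,1)&\geq h(x,u)-h(x,1)+h(u,y)-g(y)\\
&=h(x',u)-h(x',1)+h(u,y)-g(y)\geq f(x')-h(x',1).
\end{align*}
Exchanging $x$ and $x'$ gives equality.
\end{proof}

Lemmas~\ref{lem:cuts_helly}, \ref{lem:cobounded} and~\ref{lem:locally_finite} prove Theorem~\ref{thm:Z_extension}.

\begin{proof}[Proof of Theorem~\ref{thmintro:converse}]
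Write $Z\cong\Z^k$ for the kernel and $H=E/Z$. The implication $(1)\Rightarrow(2)$ is \ref{F:helly}.

$(2)\Rightarrow(3)$. By Remark~\ref{rem:transfer}, the Euler rank does not change on passing to a finite-index subgroup of $E$. So it is zero if $H$ is finite. Otherwise it is at most one, by Theorem~\ref{thmintro:euler}.

$(3)\Rightarrow(1)$. Since $E$ is finitely generated, there is a homomorphism $\psi\colon E\to\Z^{k-1}$ whose restriction to $Z$ has rank $k-1$. Write $Z=Z_1\oplus Z_2$, where $Z_1=Z\cap\ker\psi\cong\Z$. The natural map $E\to E/Z_2\times\Z^{k-1}$ is injective, and its image has finite index. The group $E/Z_2$ is Helly by Theorem~\ref{thm:Z_extension}. Finally, products of Helly graphs with the supremum metric are Helly, and finite-index subgroups of Helly groups are Helly.
\end{proof}

\section{Why these hypotheses?}\label{sec:why}

\begin{rem}[Tameness]
By \cite{HHP}, tameness cannot be dropped from Theorem~\ref{thmintro:main} or from Theorem~\ref{thmintro:euler}. Without it, everything up to Lemma~\ref{lem:bounded_or_proper} remains true. When $D$ is bounded, one still obtains a quasimorphism $g\mapsto h(x,gx)$ extending $\phi$. The centraliser of a Dehn twist does admit a quasimorphism that is unbounded on the twist, coming from the annular curve graph. These graphs are the pieces glued in to form the blow-up in \cite{HMS}. Lemma~\ref{lem:average} shows that a tame injective space could only treat them as independent $\ell^\infty$ coordinates if such quasimorphisms could be replaced by homomorphisms.
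\end{rem}

\begin{rem}[The Morse element]
Let $E$ be the fundamental group of the unit tangent bundle of a closed hyperbolic surface. By Theorem~\ref{thm:Z_extension}, $E\times E$ is Helly, although it has Euler rank two. So the Morse element is needed in Theorem~\ref{thmintro:euler}. Both alternatives of Theorem~\ref{thm:dichotomy} occur: the first for $E$, and the second for $F_2\times\Z$ acting on the $\ell^\infty$ product of a tree and a line.
\end{rem}

The genus enters only through Lemma~\ref{lem:vanish}. That lemma fails for planar subsurfaces, as it must, since braid groups are Helly. This leaves the following.

\begin{quest}\label{quest}
Which mapping class groups of genus at most one, or of genus two with $p+2b\leq3$, are virtually Helly? In particular, is the mapping class group of the closed surface of genus two virtually Helly?
\end{quest}

\end{document}
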